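\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,times}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{\textsc{Sieving short intervals\\ by arbitrary congruences}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a fundamental lemma of the sieve in which the moduli and the residues
are completely arbitrary. If $k$ residue classes leave uncovered a set of
density $\delta$, then in every interval of length $k^u$ they leave uncovered
a proportion $\delta+O(e^{-cu})$ of the integers, provided that $u$ exceeds a
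constant multiple of $(\log\log k)^2$. The error term is best possible apart
from the value of $c$. As an application we localize Hough's solution of the
minimum modulus problem of Erd\H os: $k$ classes with distinct and
sufficiently large moduli cannot cover $\exp(A\log^2k)$ consecutive integers,
where $A$ is an absolute constant. We also localize the theorem of Filaseta,
Ford, Konyagin, Pomerance and Yu on moduli in $(N,KN]$ to intervals of nearly
polynomial length, and we give versions of the fundamental lemma for the
primes and for infinite systems of congruences.
\end{abstract}

\section{Introduction}\label{intro}

The $k$ residue classes
\[
1~({\rm mod}~2),\quad 2~({\rm mod}~4),\quad 4~({\rm mod}~8),\quad\dots,\quad
2^{k-1}~({\rm mod}~2^k)
\]
contain all of $1,2,\dots,2^k-1$, although they miss $2^k$. Erd\H os
conjectured that this is the worst case, and Crittenden and Vanden
Eynden~\cite{CV} proved it: $k$ classes that cover $2^k$ consecutive integers
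cover $\Z$. (See \cite{BBMST1} for a short proof.) In the example, however,
the uncovered set has density only $2^{-k}$. One may hope that an uncovered
set of reasonable density has to appear much sooner.

Following \cite{FFKPY}, we call a finite set
$C=\{(n_1,r_1),\dots,(n_l,r_l)\}$, with each $n_i\ge2$, a \emph{residue
system}. We write $R(C)$ for the set of integers lying in none of the classes
$r_i\pmod{n_i}$, and $\delta(C)$ for its density. The moduli may be repeated.

A good deal is now known about $\delta(C)$. Filaseta, Ford, Konyagin,
Pomerance and Yu~\cite{FFKPY} showed that $\delta(C)\ge(1+o(1))/K$ when the
moduli are distinct members of $(N,KN]$ and $K$ is not too large in terms of
$N$, which settled a conjecture of Erd\H os and Graham. Building on their
work, Hough~\cite{Ho} showed that $\delta(C)>0$ whenever the moduli are
distinct and sufficiently large. Balister, Bollob\'as, Morris, Sahasrabudhe
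and Tiba~\cite{BBMST2} then gave a general lower bound for $\delta(C)$ in that
situation. These are statements about a complete period, and for moduli in
$(N,KN]$ the period can be about $e^{KN}$. For use as a sieve one needs an
answer to the following question.

\medskip
\noindent{\bf Question.}
{\em How long must an interval $I$ be, in terms of the number of classes in
$C$, before the proportion of $I$ lying in $R(C)$ is close to $\delta(C)$?}
\medskip

For $k$ classes, inclusion-exclusion gives
$\#(R(C)\cap I)=\delta(C)\#I+O(2^k)$. Much better answers are classical in two
special cases. When the moduli are primes there is the fundamental lemma of
the sieve \cite{HR}; see also \cite{EGLNV} for a version with no hypothesis on
the dimension. When all the residues are $0$ there is the Kubilius model
\cite{Ku}. Neither applies to the systems that occur in covering problems,
whose moduli share factors in every possible way and whose residues are
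unrelated. We show that no hypothesis on the moduli or the residues is needed.

\medskip
\noindent{\bf Theorem A.}
{\em There are absolute positive constants $A$ and $c$ with the following
property. Let $k\ge2$, let $C$ be any residue system with at most $k$ classes,
and let $I$ be any set of $k^u$ consecutive integers, where
$u\ge A(\log\log10k)^2$. Then}
\[
\frac{\#(R(C)\cap I)}{\#I}=\delta(C)+O(e^{-cu}).
\]

\noindent
Thus, in this range, $k$ classes that cover $k^u$ consecutive integers cover
all of $\Z$ apart from a set of density $O(e^{-cu})$. Put differently, if
$\delta=\delta(C)>0$, then the gaps in $R(C)$ are at most
\begin{equation}\label{gap}
k^{O(\log(1/\delta)+(\log\log10k)^2)}.
\end{equation}
For distinct moduli, $\log\log k$ may be replaced by $\log\log\log k$. Combined
with the density bound of \cite{BBMST2}, Theorem A gives a form of Hough's
theorem for intervals.

\medskip
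\noindent{\bf Theorem B.}
{\em There are absolute constants $N_0$ and $A$ such that $k\ge2$ residue
classes with distinct moduli, all at least $N_0$, cannot cover
$\exp(A\log^2k)$ consecutive integers.}
\medskip

\noindent
Stronger forms of Theorems A and B are proved in Section~\ref{intervals}. We
also show there that the lower bound $(1+o(1))/K$ of \cite{FFKPY} holds in
every interval of length $N^{A(\log K+(\log\log\log N)^2)}$. The examples of
Section~\ref{examples} show that the error term in Theorem A is best possible
up to the value of $c$, and that the term $\log(1/\delta)$ in \eqref{gap} is
best possible up to a factor $\log\log(1/\delta)$. In Section~\ref{further} we
sieve the primes, and we treat infinite systems.

The proofs use ideas from circuit complexity. By the Chinese remainder theorem,
a union of residue classes resembles a Boolean formula in disjunctive normal
form, with one variable for each prime. Bazzi~\cite{Ba} proved that a formula
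of this kind with $k$ terms cannot distinguish independent bits from
$O(\log^2k)$-wise independent bits; see Razborov~\cite{Ra2} for a short proof
and Tal~\cite{Ta} for a refinement. These proofs rest on H\aa stad's switching
lemma \cite{Ha} and the decay of Fourier coefficients that Linial, Mansour and
Nisan~\cite{LMN} deduced from it. In Section~\ref{switching} we prove an
arithmetic counterpart of this decay, in which the degree of a character is
replaced by its denominator.

In Section~\ref{truncation} we construct sieve weights. As in \cite{Ra2}, the
upper bound weight comes from splitting the covered set according to the first
class that covers, and approximating each piece inside its own class. Adding
up the $k$ errors loses a factor $k$. This is enough for Theorem B, but it
confines one to $u\gg\log k$. The main new step is Lemma~\ref{compare}, which
shows that with a smooth cutoff the $k$ approximations can be controlled
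simultaneously with no loss. The same lemma supplies the lower bound weight.

Two questions remain open. We do not know whether the condition on $u$ in
Theorem A can be dropped; it can when the moduli have a bounded number of prime
factors. Nor do we know whether the length in Theorem B can be replaced by a
power of $k$. For prime moduli it can, by the theorem of Iwaniec~\cite{Iw} on
Jacobsthal's function, recently sharpened in \cite{OA}.

\section{A switching lemma for congruences}\label{switching}

Throughout, $p$ is a prime, $v_p(n)$ is the exponent of $p$ in $n$, and
$\omega(n)$ is the number of distinct primes dividing $n$. We write $\mu$ for
the M\"obius function and $e(t)=e^{2\pi it}$. Implied constants, and the
positive constants $A_1,A_2,\dots$ and $c_1,c_2,\dots$, are absolute.

In this section and the next we fix a nonempty residue system
$C=\{(n_1,r_1),\dots,(n_l,r_l)\}$, together with integers $k\ge2$ and $m$ and a
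real number $y$ such that
\[
l\le k,\qquad n_i\le y,\qquad \omega(n_i)\le m\qquad(1\le i\le l).
\]
Let $M=\lcm(n_1,\dots,n_l)$. We identify $x\in\Z/M\Z$ with the list of its
coordinates $x_p\in\Z/p^{v_p(M)}\Z$. Let $\PP$ be a probability measure on
$\Z/M\Z$ under which these coordinates are independent. Until
Section~\ref{further} we need only the uniform measure. We put
\begin{equation}\label{theta}
\theta=\frac1{200\log Y},\qquad
\text{where either $Y=y$, or $\PP$ is uniform and $Y=k$.}
\end{equation}
All functions are defined on the support of $\PP$, with values in the real
numbers or in a Euclidean space, and $\|F\|^2=\E|F|^2$.

For $0\le a\le v_p(M)$, let $E_{p,a}$ be the operator that averages over $x_p$
conditionally on its class modulo $p^a$, and let $E_{p,-1}=0$. These are
orthogonal projections. They increase with $a$, and they commute. Hence the
operators
\[
\Delta_q=\prod_{p\mid M}\bigl(E_{p,v_p(q)}-E_{p,v_p(q)-1}\bigr)\qquad(q\mid M)
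\]
are mutually orthogonal projections whose sum is the identity. The letter $q$
will run over divisors of $M$. For $d\mid M$ we have
\begin{equation}\label{sums}
\sum_{q:\,q\mid d}\Delta_q=E_d,\qquad
\sum_{q:\,d\mid q}\Delta_q=\prod_{p^a\| d}(1-E_{p,a-1})=:\Pi_d,
\end{equation}
where $E_d$ is conditional expectation given $x$ modulo $d$. When $\PP$ is
uniform, $\Delta_qF$ is the part of the Fourier expansion of $F$ involving the
characters $e(ax/q)$ with $\gcd(a,q)=1$.

Let $\iota(x)$ be the least $i$ with $x\equiv r_i\pmod{n_i}$, and let
$\iota(x)=0$ if there is no such $i$. Our first lemma says that a bounded
function of $\iota(x)$ has little mass at large denominators.

\begin{lem}\label{switch}
Suppose that $F(x)$ depends only on $\iota(x)$, and that $|F(x)|\le1$ for all
$x$. Then $\sum_q q^\theta\|\Delta_qF\|^2\le3$. In particular, for $z\ge1$,
\begin{equation}\label{tail}
\sum_{q>z}\|\Delta_qF\|^2\le3z^{-\theta}.
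\end{equation}
\end{lem}

The proof is modelled on Razborov's encoding proof of the switching lemma
\cite{Ra1}. Boolean switching lemmas that depend on the number of terms
instead of their width, as ours does when $Y=k$, are also known; see
Rossman~\cite{Ro}, where convexity is used in a similar way.

\begin{proof}
We have $q^\theta=\sum_{d\mid q}J(d)$, where
$J(d)=d^\theta\prod_{p\mid d}(1-p^{-\theta})$. Therefore
\begin{equation}\label{jordan}
\sum_q q^\theta\|\Delta_qF\|^2=\sum_{d\mid M}J(d)\|\Pi_dF\|^2,
\end{equation}
and the term $d=1$ is at most $1$.

Fix $d>1$. Choose $x$ according to $\PP$. Form $x'$ from $x$ by resampling
$x_p$ conditionally on its class modulo $p^{a-1}$, independently for each
$p^a\|d$. For a set $U$ of primes dividing $d$, let $x^U$ be the point with
coordinates $x_p'$ for $p\in U$ and $x_p$ otherwise. We regard these points as
the vertices of a cube, labelled by the sets $U$. Exchanging $x_p$ with $x_p'$
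for all $p\in U$ does not change the distribution of the pair $(x,x')$. By
\eqref{sums}, $\Pi_dF(x)$ is the conditional expectation, given $x$, of the
alternating sum
\[
S=\sum_U(-1)^{\#U}F(x^U).
\]
Thus $\|\Pi_dF\|^2\le4^{\omega(d)}\PP(S\ne0)$.

A \emph{record} of length $r$ is a sequence $(i_s,d_s,W_s)_{1\le s\le r}$ of the
following kind. We have $1\le i_s\le l$, the $d_s$ are pairwise coprime
integers greater than $1$, and $W_s$ is a set of primes dividing $d_s$. Moreover,
with $M_0=1$ and $M_s=\lcm(n_{i_1},\dots,n_{i_s})$,
\begin{equation}\label{new}
v_p(M_{s-1})<v_p(d_s)\le v_p(M_s)\qquad\text{for all }p\mid d_s.
\end{equation}
If $d_1\cdots d_r=d$, we say that $(x,x')$ \emph{fits} the record when
\begin{equation}\label{fit}
\iota\bigl(x^{W_1\cup\dots\cup W_{s-1}}\bigr)=i_s\qquad(1\le s\le r).
\end{equation}

We claim that if $S\ne0$, then $(x,x')$ fits some record after we exchange
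$x_p$ with $x'_p$ for a suitable set of primes. Initially call every prime
dividing $d$ free. At the start of stage $s$, we will have made a choice
between $x_p$ and $x_p'$ for each $p\mid d_1\cdots d_{s-1}$, the other primes
dividing $d$ being free. The alternating sum of $F$ over the face of the cube
determined by these choices will be nonzero. We stop when no free prime is
left.

If there is a free prime, then $\iota$ is not constant on the face. Let $i_s$
be its least nonzero value there, attained at a vertex $\xi_s$. Let $d_s$ be the
product of those $p^a\|d$ for which $p$ is free and $p^a\mid n_{i_s}$. At any
other free prime, passing from $x_p$ to $x_p'$ does not affect the residue
modulo $n_{i_s}$. By the minimality of $i_s$, it follows that $\iota=i_s$ at
every vertex of the face that agrees with $\xi_s$ at the primes dividing $d_s$.
In particular $d_s>1$. Condition \eqref{new} holds because these primes were
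passed over at all earlier stages. The alternating sum over the face is a
signed sum of the alternating sums over the smaller faces obtained by making
choices at the primes dividing $d_s$. We select a smaller face with nonzero
sum, and let $W_s$ be the set of $p\mid d_s$ at which the selected choice
differs from that of $\xi_s$. This completes stage $s$.

When we stop, we exchange coordinates so that $x$ agrees with $\xi_s$ at the
primes dividing $d_s$, for every $s$. The vertex in \eqref{fit} then lies on
the face of stage $s$ and agrees with $\xi_s$ at the primes dividing $d_s$. This
proves the claim.

For a given record, let $\pi_s$ be the probability that the first $s$
equations in \eqref{fit} hold, with $\pi_0=1$. Put
$\sigma(d)=\prod_{p\mid d}(8\theta\log p)$. There are $2^{\omega(d)}$ possible
exchanges, and since $d\mid M_r$ we have
$8^{\omega(d)}J(d)\le M_r^\theta\sigma(d)$. Hence the terms with $d>1$ in
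\eqref{jordan} contribute at most
\begin{equation}\label{records}
\sum_{r\ge1}\ \sum_{\text{records of length }r}
\pi_r\,M_r^\theta\,\sigma(d_1)\cdots\sigma(d_r).
\end{equation}

Let $\lambda_s=\log(M_s/M_{s-1})>0$ and $Z_s=e^{16\theta\lambda_s}-1$. When
$i_1,\dots,i_s$ are given, \eqref{new} shows that
\begin{equation}\label{Zs}
\sum_{d_s,W_s}\sigma(d_s)
\le\prod_p\bigl(1+16\theta\,v_p(M_s/M_{s-1})\log p\bigr)-1\le Z_s.
\end{equation}
The number $\pi_s$ depends only on $i_s$ and the first $s-1$ entries of the
record, and $\sum_{i_s}\pi_s\le\pi_{s-1}$. Summing over $(d_r,W_r)$, then over
$i_r$, then over $(d_{r-1},W_{r-1})$, and so on, we obtain
\begin{equation}\label{subprob}
\sum_{\text{records of length }r}\pi_r\prod_{s=1}^r\frac{\sigma(d_s)}{Z_s}\le1.
\end{equation}

Consider the records with $M_r\le Y^{4r}$, so that $\theta\log M_r\le r/50$.
Using $e^t-1\le te^t$ and the inequality between the geometric and arithmetic
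means of the $\lambda_s$, we find that
\[
M_r^\theta Z_1\cdots Z_r
\le M_r^{17\theta}\left(\frac{16\theta\log M_r}{r}\right)^r
\le\bigl(0.32\,e^{0.34}\bigr)^r\le2^{-r}.
\]
By \eqref{subprob}, these records contribute at most $2^{-r}$ to the inner sum
in \eqref{records}.

If $Y=y$ there are no other records. Suppose then that $\PP$ is uniform, $Y=k$,
and $M_r>Y^{4r}$. Each $p^b\|M_r$ divides some $n_{i_s}$, and then \eqref{fit}
places a specified one of $x_p,x_p'$ in a specified class modulo $p^b$. Hence
$\pi_r\le1/M_r$. By \eqref{Zs}, each sequence $i_1,\dots,i_r$ of this kind
contributes at most $M_r^{17\theta-1}\le M_r^{-1/2}\le Y^{-2r}$. There are at
most $Y^r$ sequences, so that together they also contribute at most $2^{-r}$.
Thus \eqref{records} is at most $2$, and the lemma follows.
\end{proof}

\section{Truncation inside a residue class}\label{truncation}

Say that a function has \emph{level} $D$ if it is a sum of functions each of
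which depends only on $x$ modulo some $q\le D$ with $q\mid M$. A product of two
functions of level $D$ has level $D^2$.

Write $R=R(C)$. By Lemma~\ref{switch}, $\one_R$ is close in mean square to a
function of small level. This alone says nothing about a given short interval,
which is a negligible part of $\Z/M\Z$. We need inequalities that hold at every
point, and for these we use truncations that respect a given residue class.

Let $z\ge y$ and $H=1+\log m$. For $1\le j\le m$, let $\rho_j$ be the uniform
probability density on $[0,(\log z)/(jH)]$, and put
\[
\phi=\one_{(-\infty,\log z]}*\rho_1*\cdots*\rho_m.
\]
This is a standard way to make a cutoff with small derivatives; see
\cite[\S1.3]{Hor}. We have $0\le\phi\le1$. Also $\phi(t)=1$ for $t\le\log z$,
and $\phi(t)=0$ for $t\ge2\log z$ because $\sum_{j\le m}1/j\le H$. For $n\mid M$
define
\[
T_n=\sum_q\phi\left(\log\frac{q}{\gcd(q,n)}\right)\Delta_q.
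\]
If $n\le y$, then $T_nh$ has level $z^3$ for every function $h$.

\begin{lem}\label{local}
If $h$ vanishes on a residue class modulo $n$, then so does $T_nh$.
\end{lem}

\begin{proof}
The number $q/\gcd(q,n)$ divides $t$ if and only if $q\mid nt$. So, by
\eqref{sums}, the sum of the $\Delta_q$ with $q/\gcd(q,n)$ dividing $t$ is
$E_{\gcd(nt,M)}$. By M\"obius inversion, $T_n$ is a linear combination of
operators $E_d$ with $n\mid d$. Each of these has the required property.
\end{proof}

Next we show that the operators $T_{n_1},\dots,T_{n_l}$ are all close to $T_1$
at the same time. Let $f_i$ be the indicator function of the set where
$\iota(x)=i$.

\begin{lem}\label{compare}
Let $\kappa=1$ if $z\ge y^{48H^2}$, and let $\kappa=k$ otherwise.

{\rm(a)} For every real function $h$ there is a function $G$ of level $z^6$ such
that
\[
\max_{1\le i\le l}\bigl(T_{n_i}h(x)-T_1h(x)\bigr)^2\le G(x)\quad\text{for all }x,
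\qquad \E G\le\kappa\sum_{q>z}\|\Delta_qh\|^2.
\]

{\rm(b)} We have
$\bigl\|\sum_{i=1}^l(T_{n_i}-T_1)f_i\bigr\|^2\le3\kappa z^{-\theta}$.
\end{lem}

\begin{proof}
The operator $T_{n_i}-T_1$ multiplies $\Delta_qh$ by a number in $[-1,1]$, which
is $0$ for $q\le z$. When $\kappa=k$ we may therefore take
$G=\sum_i(T_{n_i}h-T_1h)^2$ in (a). In this case (b) follows from the
Cauchy--Schwarz inequality and \eqref{tail}, applied to $F=(f_1,\dots,f_l)$.

Now suppose that $z\ge y^{48H^2}$. Let $\mathcal D$ be the set of integers $d>1$
that divide some $n_i$. For $d\in\mathcal D$ put
\[
\gamma(q,d)=\sum_{t\mid d}\mu(d/t)\,\phi\bigl(\log(q/t)\bigr)\quad
\text{if }d\mid q,
\]
put $\gamma(q,d)=0$ if $d\nmid q$, and let $\Gamma_d=\sum_q\gamma(q,d)\Delta_q$.
M\"obius inversion over the divisors of $\gcd(q,n_i)$ gives
\begin{equation}\label{expand}
T_{n_i}-T_1=\sum_{d\mid n_i,\ d>1}\Gamma_d.
\end{equation}

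Let $a=\omega(d)$, so that $1\le a\le m$. Up to sign, $\gamma(q,d)$ is an
$a$-fold difference of $\phi$, with steps $\log p$ for $p\mid d$, taken at points
between $\log(q/d)$ and $\log q$. It therefore vanishes unless $z<q<z^3$. A
difference of $\rho_j$ with step $t$ has $L^1$-norm at most $2tjH/\log z$.
Letting the $a$ differences act on $\rho_1,\dots,\rho_a$, one on each, we get
\begin{equation}\label{gamma}
|\gamma(q,d)|\le a!\left(\frac{2H}{\log z}\right)^a\prod_{p\mid d}\log p.
\end{equation}

We introduce the weights
\[
b(d)=\omega(d)!\prod_{p\mid d}\frac{\log p}{2\log y}.
\]
For every positive integer $n$, expanding the $a$-th power of
$\log n=\sum_pv_p(n)\log p$ shows that
\begin{equation}\label{symm}
\sum_{\substack{d\mid n\\ \omega(d)=a}}\ \prod_{p\mid d}\log p
\le\frac{(\log n)^a}{a!}.
\end{equation}
Taking $n=n_i$ gives
\begin{equation}\label{rows}
\sum_{d\mid n_i,\ d>1}b(d)\le\sum_{a\ge1}2^{-a}=1.
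\end{equation}
Taking $n=q<z^3$ in \eqref{symm} and using \eqref{gamma} gives
\begin{equation}\label{columns}
\sum_{d\in\mathcal D}\frac{\gamma(q,d)^2}{b(d)}
\le\sum_{a\ge1}a!\left(\frac{8H^2\log y}{\log^2z}\right)^a\frac{(3\log z)^a}{a!}
=\sum_{a\ge1}\left(\frac{24H^2\log y}{\log z}\right)^a\le1.
\end{equation}

For (a), take $G=\sum_{d\in\mathcal D}(\Gamma_dh)^2/b(d)$. The pointwise
inequality follows from \eqref{expand}, \eqref{rows} and the Cauchy--Schwarz
inequality. The bound for $\E G$ follows from \eqref{columns}.

For (b), let $F_d=\sum_{i:\,d\mid n_i}f_i$. The vector
$F=(b(d)^{1/2}F_d)_{d\in\mathcal D}$ depends only on $\iota(x)$, and $|F|\le1$ by
\eqref{rows}. By \eqref{expand}, the function in (b) is $\sum_d\Gamma_dF_d$. So
the Cauchy--Schwarz inequality and \eqref{columns} bound the square of its norm
by
\[
\sum_{q>z}\Bigl\|\sum_{d\in\mathcal D}\gamma(q,d)\Delta_qF_d\Bigr\|^2
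\le\sum_{q>z}\sum_{d\in\mathcal D}b(d)\|\Delta_qF_d\|^2
=\sum_{q>z}\|\Delta_qF\|^2.
\]
This is at most $3z^{-\theta}$ by \eqref{tail}.
\end{proof}

We can now construct upper and lower bound sieve weights for any residue
system.

\begin{thm}\label{weights}
Let $D\ge y^6$, and let $Y$ be as in \eqref{theta}. Put $\kappa=1$ if
$D\ge y^{288(1+\log m)^2}$ and $\kappa=k$ otherwise, and put
\[
\eps=\kappa^{1/2}\exp\left(-\frac{\log D}{2400\log Y}\right).
\]
There are functions $w^-$ and $w^+$ of level $D$ such that
\[
w^-\le\one_R\le w^+,\qquad \E|w^\pm-\one_R|\le12\eps,\qquad \E|w^\pm|\le13.
\]
\end{thm}

\begin{proof}
If $\eps\ge1$, take $w^-=0$ and $w^+=1$. Suppose that $\eps<1$, in which case
the third assertion follows from the second. Let $z=D^{1/6}$. Then $\kappa$ is as
in Lemma~\ref{compare}, and $\eps^2=\kappa z^{-\theta}$.

Let $f=1-\one_R=\sum_if_i$, and set
\[
\tilde f=\sum_{i=1}^lT_{n_i}f_i,\qquad w^+=(1-\tilde f)^2.
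\]
By Lemma~\ref{local}, $T_{n_i}f_i$ vanishes outside the class $r_i\pmod{n_i}$.
Hence $\tilde f=0$ on $R$, and so $w^+-\one_R=(f-\tilde f)^2\ge0$. By \eqref{tail}
we have $\|f-T_1f\|^2\le3\eps^2$, and by Lemma~\ref{compare}(b) we have
$\|\tilde f-T_1f\|^2\le3\eps^2$. Therefore $\E(w^+-\one_R)\le12\eps^2$.

Next let $g=T_1\one_R$, let $G$ be given by Lemma~\ref{compare}(a) with
$h=\one_R$, and set
\[
w^-=2g-g^2-\eps-G/\eps.
\]
Clearly $w^-\le1$ everywhere. If $x\equiv r_i\pmod{n_i}$, then
$T_{n_i}\one_R(x)=0$ by Lemma~\ref{local}, so that $g(x)^2\le G(x)$. Hence
$2g(x)\le\eps+G(x)/\eps$, and $w^-(x)\le0$. This shows that $w^-\le\one_R$.
Finally $\E g=\PP(R)$ and $\E g^2\le\PP(R)$, while $\E G\le3\eps^2$ by
\eqref{tail}. Thus $\E w^-\ge\PP(R)-4\eps$.
\end{proof}

\section{The uncovered set in short intervals}\label{intervals}

The first theorem of this section contains Theorem A.

\begin{thm}\label{fundamental}
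Let $k\ge2$, let $C$ be a residue system with at most $k$ classes, and let $I$ be
a set of $L=k^u$ consecutive integers. Suppose that one of the following holds,
where $A_1$ is a sufficiently large constant.

{\rm(a)} We have $u\ge A_1(\log\log10k)^2$.

{\rm(b)} The moduli are distinct, and $u\ge A_1(\log\log\log100k)^2$.

{\rm(c)} Every modulus has at most $m$ distinct prime factors, and
$u\ge A_1(\log2m)^2$.

\noindent Then
\[
\frac{\#(R(C)\cap I)}{L}=\delta(C)+O\bigl(e^{-u/20000}\bigr).
\]
\end{thm}

\begin{proof}
We may assume that $u\ge48$. Deleting a class of modulus $n$ changes
$\delta(C)$ by at most $1/n$, and changes the left side by at most $1/n+1/L$.
Since $k/L\le2^{1-u}$, we are free to delete classes whose moduli have
reciprocal sum $O(e^{-u/20000})$. If no class remains, there is nothing more to
prove.

We use the uniform measure, with $Y=k$ and $D=L^{1/4}$. A function $w$ of level
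$D$ with $\E|w|\le13$ is a combination of at most $D^2$ characters $e(ax/q)$ with
$q\le D$, and its coefficients have size at most $13$. The sum over $I$ of a
nontrivial one of these characters has size at most $D$. Hence
\[
\sum_{x\in I}w(x)=L\,\E w+O(D^3).
\]
Apply this to the weights of Theorem~\ref{weights}. When all the moduli are at
most $y\le D^{1/6}$, we obtain
\begin{equation}\label{basic}
\frac{\#(R(C)\cap I)}{L}=\delta(C)+O\bigl(\kappa^{1/2}e^{-u/9600}+L^{-1/4}\bigr).
\end{equation}

Suppose first that $u\ge10^4\log k$. Take $y=D^{1/6}$ and delete the classes with
larger modulus, whose reciprocal sum is at most $k/y\le k^{-u/48}$. Since
$\kappa^{1/2}\le k^{1/2}\le e^{u/20000}$, the theorem follows from \eqref{basic}.

Now suppose that $u<10^4\log k$. Take $y=k^2$ and delete the classes with larger
modulus, whose reciprocal sum is at most $1/k\le e^{-u/10^4}$. If the remaining
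moduli have at most $m$ distinct prime factors, then \eqref{basic} holds with
$\kappa=1$ as soon as
\begin{equation}\label{need}
u\ge2304(1+\log m)^2.
\end{equation}
This settles case (c). It also settles case (a), where we may take
$m=\lfloor3\log k\rfloor$.

In case (b), let $m=\lceil u+3\log(1+2\log k)\rceil$. The moduli with more than
$m$ distinct prime factors have reciprocal sum at most
\[
2^{-m}\sum_{n\le k^2}\frac{2^{\omega(n)}}n\le2^{-m}(1+2\log k)^2\le2^{-u},
\]
so we may delete them too. Since $1+\log m\ll\log u+\log\log\log100k$, condition
\eqref{need} holds when $A_1$ is large enough.
\end{proof}

The bound \eqref{gap} follows on choosing $u$ so that the error term is less
than $\delta(C)$. In the same way, any lower bound for $\delta(C)$ now becomes a
statement about intervals. Our next result contains Theorem B.

\begin{thm}\label{hough}
There are constants $N_0,A_2,A_3$ such that the following holds. If $C$ has
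$k\ge2$ classes, with distinct moduli all at least $N_0$, then
$\delta(C)\ge k^{-A_2}$. Moreover, every set $I$ of $L\ge\exp(A_3\log^2k)$
consecutive integers satisfies
\[
\bigl|\#(R(C)\cap I)-\delta(C)L\bigr|\le\frac{\delta(C)L}{k}.
\]
\end{thm}

\begin{proof}
Let $\psi(n)=\prod_{p\mid n}(1+(\log p)^4/p)$. Theorem 1.1 of \cite{BBMST2}
provides a number $N_0$ such that, whenever the moduli are distinct and at least
$N_0$,
\begin{equation}\label{bbmst}
\delta(C)\ge\frac12\exp\Bigl(-4\sum_{i=1}^k\frac{\psi(n_i)}{n_i}\Bigr).
\end{equation}
We have
\[
\sum_{n\le t}\psi(n)\le\sum_{n\le t}\psi(n)^2
\le t\prod_p\left(1+\frac{\psi(p)^2-1}p\right)\ll t.
\]
So the moduli up to $k$ contribute $O(\log k)$ to the sum in \eqref{bbmst}. By
the Cauchy--Schwarz inequality, the others contribute at most
\[
k^{1/2}\Bigl(\sum_{n>k}\frac{\psi(n)^2}{n^2}\Bigr)^{1/2}\ll1.
\]
Hence $\delta(C)\ge k^{-A_2}$. We have $L=k^u$ with $u\ge A_3\log k$. If $A_3$ is
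large, then Theorem~\ref{fundamental}(a) applies, and its error term is at most
$k^{-A_2-1}$.
\end{proof}

\begin{remark}
The length in Theorem~\ref{hough} cannot be reduced below the order of $k^2$.
Given an interval of $L\le j^2/N$ integers, choose classes modulo
$N+1,\dots,N+j$ greedily. At most $LN/(N+j)\le j$ of the integers survive, and
$j$ further classes remove them.
\end{remark}

For the moduli considered by Erd\H os and Graham, much shorter intervals
suffice.

\begin{thm}\label{EG}
Fix $0<b<1/2$, and let $1<K\le\exp(b\log N\log\log\log N/\log\log N)$. Suppose
that the moduli of $C$ are distinct members of $(N,KN]$, and put
$\alpha=\prod_i(1-1/n_i)$. Then, as $N\to\infty$, every set $I$ of
\[
L\ge N^{A_4(\log K+(\log\log\log N)^2)}
\]
consecutive integers satisfies
$\#(R(C)\cap I)\ge(1+o(1))\alpha L\ge(1+o(1))L/K$.
\end{thm}

\begin{proof}
Theorem B of \cite{FFKPY} gives $\delta(C)\ge(1+o(1))\alpha$ under these
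hypotheses, and $\alpha\ge\lfloor N\rfloor/\lfloor KN\rfloor=(1+o(1))/K$. We use
Theorem~\ref{fundamental}(b) with $k=\lfloor N^2\rfloor$, so that
$u\ge\frac12A_4(\log K+(\log\log\log N)^2)$. If $A_4$ is large, the theorem
applies and its error term is $o(1/K)$.
\end{proof}

\section{Intervals that are too short}\label{examples}

Here we show that neither the error term in Theorem A nor the dependence on
$\delta$ in \eqref{gap} can be much improved. Both examples come from a single
linear relation that holds approximately throughout the interval.

\begin{thm}\label{sharp}
Let $k$ be sufficiently large, let $u$ be an integer with $1\le u\le k^{1/4}$,
and let $I=\{1,2,\dots,k^u\}$. Put $t=3u+3$.

{\rm(a)} There is a system $C$ with at most $k$ classes such that
\[
\left|\frac{\#(R(C)\cap I)}{\#I}-\delta(C)\right|\ge\frac1{2\pi^{t}}.
\]

{\rm(b)} There is a system $C$ with at most $k$ classes that covers $I$ and has
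$\delta(C)\ge(4t)^{-t}$.
\end{thm}

\begin{proof}
By the prime number theorem we may choose distinct primes $p_1,\dots,p_t$ in
$(\frac12\sqrt k,\sqrt k\,]$. Each of them exceeds both $4t$ and $k^{1/3}$, so
their product $Q$ is at least $k^{u+1}$. Any residue system with these moduli has
at most $t\sqrt k\le k$ classes. Let $a_j$ be an inverse of $Q/p_j$ modulo $p_j$.
For every integer $x$ we have
\begin{equation}\label{relation}
\sum_{j=1}^t\frac{a_jx}{p_j}\equiv\frac xQ\pmod1,
\end{equation}
and $0<x/Q\le1/k$ for $x\in I$.

For (b), remove all classes modulo $p_j$ except those in which the fractional
part of $a_jx/p_j$ lies in $[1/(4t),3/(4t)]$. At least
$p_j/(2t)-1\ge p_j/(4t)$ classes are kept, so $\delta(C)\ge(4t)^{-t}$. By
\eqref{relation}, the fractional part of $x/Q$ lies in $[1/4,3/4]$ for every
$x\in R(C)$. Hence $R(C)$ does not meet $I$.

For (a), let $\mathbf s=(s_1,\dots,s_t)$ with $s_j\in\Z/p_j\Z$. Remove all
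classes modulo $p_j$ except those in which $a_jx-s_j$ is congruent to one of
$0,1,\dots,(p_j-1)/2$, and call the resulting system $C_{\mathbf s}$. The density
$\delta(C_{\mathbf s})$ does not depend on $\mathbf s$. By \eqref{relation},
\[
\frac1Q\sum_{\mathbf s}
\left(\frac{\#(R(C_{\mathbf s})\cap I)}{\#I}-\delta(C_{\mathbf s})\right)
e\Bigl(\sum_j\frac{s_j}{p_j}\Bigr)
=\frac{\eta_1\cdots\eta_t}{\#I}\sum_{x\in I}e(x/Q),
\]
where $\eta_j=p_j^{-1}\sum_{0\le h<p_j/2}e(-h/p_j)$. We have
$|\eta_j|=1/(2p_j\sin(\pi/2p_j))\ge1/\pi$, and each $e(x/Q)$ with $x\in I$ has
real part at least $1/2$. So some $C_{\mathbf s}$ satisfies (a).
\end{proof}

\section{Primes and infinite systems}\label{further}

Theorem~\ref{weights} allows any product measure, so it can be used to sieve
sequences other than intervals. We illustrate this with the primes. Let
$\delta^*(C)$ be the proportion of the reduced classes modulo $M$ that lie in
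$R(C)$.

We use Gallagher's prime number theorem \cite{Ga}, in the form given in
\cite[Lemmas 4.1 and 4.3]{MV}. For a suitable $c_1$, the $L$-functions of the
primitive characters of conductor at most $D$ have among them at most one real
zero $\beta>1-c_1/\log D$, the \emph{exceptional zero} for $D$. If
$\exp(\sqrt{\log X})\le D\le X^{c_2}$, then
\begin{equation}\label{gallagher}
\Bigl|\sum_{p\le X}\log p-X\Bigr|
+\sum_{\chi}\Bigl|\sum_{p\le X}\chi(p)\log p\Bigr|
\ll X\exp\left(-c_3\frac{\log X}{\log D}\right)+X^\beta,
\end{equation}
where $\chi$ runs over the nontrivial primitive characters of conductor at most
$D$. The term $X^\beta$ is omitted, here and below, if there is no exceptional
zero.

\begin{thm}\label{primes}
Let $y\ge3$, and let $C$ be any residue system with moduli at most $y$. If
$X=y^u$ with $u\ge A_5(\log\log10y)^4$, then
\[
\sum_{\substack{p\le X\\ p\in R(C)}}\log p
=\delta^*(C)X+O\bigl(Xe^{-c_4\sqrt u}+X^\beta\bigr),
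\]
where $\beta$ is the exceptional zero for $D=y^{\sqrt u}$.
\end{thm}

\begin{proof}
Let $\PP$ be uniform on the reduced classes modulo $M$. Apply
Theorem~\ref{weights} with $Y=y$ and $m=\lfloor2\log y\rfloor$. If $A_5$ is large,
then $\kappa=1$ and $\eps=e^{-\sqrt u/2400}$. On the integers coprime to $M$, the
function $w^\pm-\E w^\pm$ is a combination of nontrivial primitive characters of
conductor at most $D$, with coefficients of size at most $13$. There are at most
$D^2$ such characters, and the primes dividing $M$ are at most $y$. Also
$\log D=\sqrt{\log X\log y}$ and $\log X/\log D=\sqrt u$, so that
\eqref{gallagher} applies. It gives
\[
\sum_{p\le X,\ p\nmid M}w^\pm(p)\log p
=X\,\E w^\pm+O\bigl(Xe^{-c_3\sqrt u}+X^\beta+D^2y\bigr).
\]
Since $\E w^\pm=\delta^*(C)+O(\eps)$ and $D^2y\le X^{1/2}$, the theorem follows.
\end{proof}

Finally we consider infinitely many congruences. Besicovitch~\cite{Be} showed
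that the sifted set need not have a natural density, even when all the residues
are $0$. The density does exist if each modulus starts to act only after a
slightly superpolynomial delay, however many classes it removes.

\begin{thm}\label{infinite}
For each $n\ge2$, let $\Omega_n$ be any set of residue classes modulo $n$, and put
$t(n)=n^{8A_1(\log\log10n)^2}$. Let $\mathcal R$ be the set of positive integers
$x$ such that $x\bmod n\notin\Omega_n$ whenever $t(n)\le x$. Then $\mathcal R$ has
a natural density. It equals $\lim_{y\to\infty}\delta(C_y)$, where $C_y$ consists
of the classes in the sets $\Omega_n$ with $n\le y$.
\end{thm}

\begin{proof}
The numbers $\delta(C_y)$ decrease to a limit $\delta$. For each $y$, all but
finitely many members of $\mathcal R$ lie in $R(C_y)$. So the upper density of
$\mathcal R$ is at most $\delta$.

Given a large integer $X$, let $y$ be the largest integer with $t(y)\le X$. Then
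$\mathcal R$ contains $R(C_y)\cap[1,X]$. The system $C_y$ has at most $k=y^2$
classes, and $X=k^u$ with
\[
u\ge4A_1(\log\log10y)^2\ge A_1(\log\log10k)^2.
\]
Since $u\to\infty$ with $X$, Theorem~\ref{fundamental}(a) shows that
$\#(\mathcal R\cap[1,X])\ge(\delta-o(1))X$.
\end{proof}

\end{document}
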